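\documentclass[a4paper,12pt]{amsart}
\usepackage{amsfonts,amssymb,enumerate}
\usepackage[margin=2.5cm]{geometry}

\def\C{\mathbb{C}}\def\R{\mathbb{R}}\def\Q{\mathbb{Q}}\def\Z{\mathbb{Z}}\def\P{\mathbb{P}}
\def\cO{\mathcal O}\def\cE{\mathcal E}\def\cN{\mathcal N}\def\cH{\mathcal H}\def\cK{\mathcal K}\def\cD{\mathcal D}
\def\al{\alpha}\def\be{\beta}\def\ga{\gamma}\def\de{\delta}\def\ep{\epsilon}\def\si{\sigma}
\def\Om{\Omega}\def\Si{\Sigma}\def\Ga{\Gamma}\def\smin{\setminus}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\Def}{Def}

\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Theorem}[Lemma]{Theorem}
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Definition}[Lemma]{Definition}
\theoremstyle{definition}
\newtheorem{Remark}[Lemma]{Remark}

\title[Nash approximation for atlases]{On Nash approximation for atlases:\\ compact complex manifolds that cannot be glued\\ by algebraic functions}
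\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
By a theorem of Nash, every compact smooth manifold has an atlas with real-algebraic transition maps. The complex counterpart asks whether every compact complex manifold can be glued from open subsets of $\C^n$ by algebraic (Nash) biholomorphisms. This is much weaker than algebraicity, e.g. it holds for all complex tori. The approximation theorems of Artin type do not decide the question, because the cocycle condition composes the unknown maps with each other.

\medskip

We prove that the answer is negative in all sufficiently large dimensions. Namely:
\begin{itemize}
\item There are compact complex manifolds that have no Nash atlas, and whose small deformations have none either.
\item Their complex structure cannot even be made semialgebraic of class $C^k$, for $k\gg1$.
\end{itemize}

The obstruction comes from computability. We construct a compact complex manifold over $\P^1\times\P^1$ with a family of rational curves lying over the graph of a holomorphic function $g$. The numbers $g(2^{-e})$ are rational, but no algorithm finds their numerators and denominators. Nash atlases on certain auxiliary manifolds would supply such an algorithm.
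\end{abstract}
\maketitle
\setcounter{tocdepth}{1}\tableofcontents

\section{Introduction}

\subsection{Nash approximation for equations}
A holomorphic function is called \emph{Nash} if near each point it satisfies a non-trivial polynomial equation, $P(z,f(z))=0$. Holomorphic solutions of polynomial systems $F(z,y(z))=0$ can be approximated by Nash solutions. This holds for germs, \cite{Artin}, and on polynomially convex compact sets, \cite{Lempert}. There are also versions in which an unknown map is composed with a prescribed Nash map, \cite{Shiota}, \cite{FQS}.

\subsection{Nash approximation for atlases}
A complex manifold is a solution of the cocycle equations $g_{ij}\circ g_{jk}=g_{ik}$. Here all the maps are unknown, and the results above do not apply. Call a holomorphic atlas \emph{Nash} if all its transition maps are Nash. There are two basic questions.
\begin{itemize}
\item {\bf Existence:} \emph{Does every compact complex manifold have a Nash atlas?}
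\item {\bf Approximation:} \emph{Does it at least have arbitrarily small deformations with Nash atlases?}
\end{itemize}
For compact smooth manifolds and real Nash maps the answer is positive, \cite{Nash}.

\begin{Remark}\label{Rem.Intro}
\begin{enumerate}[\bf i.]
\item Projective and Moishezon manifolds have Nash atlases. So do the free quotients of open subsets of algebraic manifolds by discrete groups of algebraic automorphisms. These include the tori, the linear Hopf manifolds and the Inoue surfaces. Relatively compact domains in Stein manifolds have Nash atlases by \cite{Stout}.

\item Thus the absence of meromorphic functions is no obstruction. Neither is the homotopy type of Voisin's manifolds, \cite{Voisin}, that are obtained by blowing up subtori in a torus. We know of no earlier example of a compact complex manifold without a Nash atlas.

\item The closest problem in the literature is that of Bogomolov, studied by Demailly and Gaussier, \cite{DG}. It asks to realize a compact complex manifold as a smooth transversal to an algebraic foliation. The charts are then local first integrals of the foliation, and these are usually transcendental. So this is a different condition.
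\end{enumerate}
\end{Remark}

\subsection{Results}
A \emph{semialgebraic $C^k$-model} of a compact complex manifold is a $C^{k+1}$-embedding into $\R^N$ for which both the image and the tensor of the complex structure are semialgebraic. A Nash atlas gives such models for all $k$, see Lemma \ref{Thm.Atlas.gives.Model}. (So does a transversal as in Remark \ref{Rem.Intro}.iii, once it is moved to a Nash submanifold.)

\medskip\noindent
{\bf Theorem \ref{Thm.Main}.} \emph{In every sufficiently large dimension there exist a compact complex manifold $Y$ and an integer $k$ such that neither $Y$ nor any sufficiently small deformation of $Y$ has a semialgebraic $C^k$-model. In particular, none of these manifolds has a Nash atlas.}

\medskip

Hence both questions have negative answers. Two steps of the proof may be useful elsewhere.
\begin{itemize}
\item {\bf Theorem \ref{Thm.Curves}.} (roughly) \emph{There is a compact complex manifold $W$, a holomorphic map $\rho:W\to\P^1\times\P^1$ and a maximal family of rational curves $C_s\subset W$, with $\rho(C_s)=(s,g(s))$, such that $g(2^{-e})$ is a non-computable sequence of fractions.}
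\item {\bf Lemma \ref{Thm.Uniform.Stability}.} (roughly) \emph{The fibration $\P(\cO\oplus L)\to Z$ survives perturbations of the complex structure. The admissible size of a perturbation, measured in local trivializations, does not depend on $L$.}
\end{itemize}

\subsection{The plan of the proof, and related ideas}
\begin{itemize}
\item (\S\ref{Sec.Curves}) We list the runs of a machine in a series $\Phi$ of Mahler type. This series glues two affine bundles over a compact quotient of an open set in a toric variety. Lifting a rational curve to the glued bundle extracts a constant term of $\Phi$. Only the correct halting runs contribute to it.
\item (\S\ref{Sec.Chern}) Periods of K3 surfaces convert the equality $g(x)=y$, for $x,y\in\Q$, into the existence of a vector bundle with prescribed $c_2$ on a small deformation of one fixed manifold $Z$.
\item (\S\ref{Sec.Stability}, \S\ref{Sec.Main}) A semialgebraic model of a suitable $\P^1$-bundle over such a deformation certifies that $g(x)=y$. By Tarski's theorem one can search for these certificates. As $g(2^{-e})$ is not computable, some searches must fail.
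\end{itemize}

Several ingredients have a history. Compact quotients of toric type by $\Z$ appear in \cite{Oda}, \cite{Tsuchihashi}, \cite{IOP}. Interpolation series with rational values go back to Weierstrass and St\"ackel, \cite{Stackel}. Blowing up graphs in order to record maps is a device of \cite{Voisin}. Undecidability for power series solutions of algebraic differential equations is proved in \cite{DL}. Tarski's algorithm is played against an undecidable problem in \cite{Nabutovsky} and \cite{ABB}, where the outcome is the absence of recursive complexity bounds.

\section{Definitions and preliminaries}

\subsection{Conventions and semialgebraic models}\label{Sec.Conventions}
\begin{enumerate}[\bf i.]
\item Manifolds are connected. The normal bundle of a submanifold $S$ is denoted by $\cN_S$. In a small deformation we identify the cohomology groups of the fibres by parallel transport.
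\item A sequence in $\Q$ is \emph{computable} if some algorithm outputs its numerators and denominators. A set is \emph{recursively enumerable} if some algorithm lists its elements.
\item (\cite{Tarski}) There is an algorithm that decides the truth of any first-order sentence about $(\R,+,\cdot,<)$ with real algebraic parameters.
\item (\cite{Nash}, \cite{CS}) A compact smooth manifold is diffeomorphic to a Nash submanifold of some $\R^N$ that is defined over the real algebraic numbers.
\end{enumerate}

\begin{Lemma}\label{Thm.Atlas.gives.Model}
A compact complex manifold with a Nash atlas has a semialgebraic $C^k$-model for every $k$.
\end{Lemma}
\begin{proof}
After affine changes of coordinates, take finitely many charts $z_i$ that contain the closed unit balls $B_i$, and whose open unit balls cover the manifold. A Nash function is semialgebraic on a small ball around each point of its domain. As $B_i\cap B_j$ is compact, its images in the two charts, and the transition map between these images, are semialgebraic. Put $\chi_i=\max(0,1-|z_i|^2)^{k+2}$, extended by zero. Then $(\chi_i,\chi_iz_i)_i$ is the needed embedding.
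\end{proof}

\subsection{The classical theorems on deformations}\label{Sec.Deformations}
Below $Z,V,M$ are compact complex manifolds.
\begin{enumerate}[\bf i.]
\item (\emph{Kuranishi's theorem}, \cite{Kuranishi}, \cite[Chapter 4]{MK}) There is a family over an analytic germ $\Def(Z)$ that induces every deformation of $Z$. Moreover, there is an integer $l\ge1$ with the following property. For each neighbourhood of $o\in\Def(Z)$ there is $\de>0$ such that any smooth integrable structure that is $\de$-close to $J_Z$ in $C^l$ is isomorphic to a fibre over this neighbourhood, by a diffeomorphism isotopic to the identity.

\item (\emph{Stability of blowups and of fibrations}, \cite{Kodaira.63}, \cite{Horikawa}) Consider deformations over smooth germs. Every deformation of the blowup of $V$ along disjoint submanifolds (of codimension at least two) is the blowup of a deformation of $V$ along deformations of these submanifolds. If $V\to M$ is a fibre bundle whose fibre satisfies $H^1(\cO)=0$, then every deformation of $V$ extends to a deformation of the map $V\to M$, the target being deformed too.

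\item (\emph{Deformations of submanifolds}, \cite{Pourcin}, \cite{Kodaira.62}) The compact subspaces in the fibres of a family are parameterized by the relative Douady space. The Douady space of $M$ has tangent space $H^0(\cN_S)$ at a submanifold $S$. It is smooth there if $H^1(\cN_S)=0$, and here the ambient manifold need not be compact. In particular, a smooth rational curve with trivial normal bundle has a neighbourhood isomorphic to (ball)$\times\P^1$.

\item Take a product of K3 surfaces and projective lines. By the K\"unneth formula, its $H^1(T)$ is the direct sum of those of the factors. The factors are unobstructed. Hence every deformation of this product is a product of deformations of the factors.

\item (\emph{Newlander--Nirenberg with finite smoothness}, \cite{NW}) An almost complex structure of class $C^k$, $k\ge2$, with zero Nijenhuis tensor has holomorphic charts of class $C^k$.
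\end{enumerate}

\subsection{A queue machine}\label{Sec.Machine}
A \emph{queue machine} has letters $1,\dots,p$, finitely many states, and instructions $(q,a)\mapsto(q',\mathbf b)$, at most one for each pair $(q,a)$. Here $\mathbf b$ is a word of length at most two. The instruction applies when the state is $q$ and the queue begins with the letter $a$. It deletes this letter, appends $\mathbf b$ at the end, and passes to the state $q'$. No instruction enters the initial state $q_{in}$, and none leaves the final state $q_{out}$. Put
\[
H:=\{e\ge1\ |\ \text{from $q_{in}$ with queue $1^{e+1}$ the machine reaches $q_{out}$ with empty queue}\}.
\]

We fix a machine for which \emph{$H$ is undecidable}. To get one, take a register machine with undecidable halting set, \cite{Minsky}. Store the $i$-th register as the number of letters $i$ in the queue. The first step replaces one letter $1$ by a marker. Each increment, decrement or zero test is done while rotating the queue once, up to the marker. On halting, the queue is erased.

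\section{Rational curves whose position is not computable}\label{Sec.Curves}

\begin{Theorem}\label{Thm.Curves}
There exist a compact complex manifold $W$, a holomorphic map $\rho:W\to\P^1\times\P^1$, a holomorphic family of smooth rational curves $C_s\subset W$, for $|s|<\frac14$, and a holomorphic function $g$ with $|g|<1$, satisfying:
\begin{enumerate}[\rm 1.]
\item $\rho(C_s)=(s,g(s))$ and $h^0(\cN_{C_0})=1$.
\item The numbers $g(2^{-e})$, $e\ge3$, are rational, and this sequence is not computable.
\end{enumerate}
\end{Theorem}
The proof occupies this section.

\subsection{Preparations}\label{Sec.Torus}
Let $p$ be the number of letters in \S\ref{Sec.Machine}. Take the matrix $B=\left(\begin{smallmatrix}p+3&-1\\1&0\end{smallmatrix}\right)$, with eigenvalues $\mu>1>\mu^{-1}$. Denote by $n_j$ the upper left entry of $B^j$. Then $n_0=1$ and $n_{j+1}\ge(p+2)n_j$. Hence $(p+1)\sum_{i<j}n_i<n_j$, and therefore:
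\begin{equation}\label{Eq.digits}
\text{if a finite sum $\textstyle\sum d_jn_j$ vanishes, with $d_j\in\Z$ and $|d_j|\le p+1$, then all $d_j$ vanish.}
\end{equation}

On the lattice $N=(\Z^2)^{\oplus5}\oplus\Z$ take the automorphism
\[
A=B^4\oplus B^3\oplus B^2\oplus B\oplus\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)\oplus1.
\]
It induces an automorphism $f$ of the torus $T=N\otimes\C^*$. The map $\ord:=-\log|\cdot|:T\to N_\R$ satisfies $\ord\circ f=A\circ\ord$. We identify the characters of $T$ with integral linear forms on $N$.

Let $\kappa,\eta,\xi,\theta,u$ be the first coordinates of the blocks number $2,3,4,5,6$. Let $\eta'$ be the form $\eta\circ B$ on the third block. With $\mathbf e_1,\mathbf e_2$ the basis of $\Z^2$, put
\[
v=(\mathbf e_1,0,\mathbf e_1,\mathbf e_1,0,0),\qquad w=(0,\mathbf e_1,0,0,\mathbf e_2,0),\qquad w'=(0,0,0,0,0,1).
\]
For $s\neq-1$ define the curve $z_s(t)=t^v\cdot(\frac12)^w\cdot(1+s)^{w'}\in T$. At the point $f^j(z_s(t))$ the characters take the values
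\begin{equation}\label{Eq.values}
\xi=t^{n_j},\quad \eta=t^{n_{2j}},\quad \eta'=t^{n_{2j+1}},\quad \kappa=2^{-n_{3j}},\quad \theta=2^{-j},\quad u=1+s.
\end{equation}

The two largest eigenvalues of $A$ are $\mu^4$ and $\mu^3$. Accordingly write $x=(\al,\be,x')\in N_\R$, so that $Ax=(\mu^4\al,\mu^3\be,A'x')$. Choose a norm with $\|A'\|\le\mu^{5/2}$, and choose the signs so that $\al(v)>0$ and $\be(w)>0$. Note that $\al$ vanishes on $w,w'$, while $\be$ vanishes on $v,w'$. Put
\[
h_+=|\al|+\max(\be,0),\qquad h_-=|x'|+\max(-\be,0),\qquad h_0=\frac{h_+}{h_-},\qquad h_1=\frac{h_+}{1+h_-}.
\]
Here $h_0:N_\R\smin\{0\}\to[0,\infty]$ is continuous and constant on rays. Checking the cases $\be\ge0$ and $\be<0$ one gets, for a constant $\Lambda$:
\begin{equation}\label{Eq.growth}
\sqrt\mu\cdot h_i(x)\le h_i(Ax)\le\Lambda\cdot h_i(x),\qquad i=0,1.
\end{equation}
Finally put $\cD=\{h_+>0,\ h_->0\}$. This open cone contains $\pm v$. It is covered by the three half-spaces $\{\al>0\}$, $\{-\al>0\}$, $\{\be>0\}$.

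\subsection{A compact quotient}

\begin{Lemma}\label{Thm.Fan}
There is an $A$-invariant rational fan $\Si$ with support $\cD\cup\{0\}$ and with finitely many $A$-orbits of cones, such that $\pm v$ span rays of $\Si$, and for each $\si\in\Si$ one of the forms $\al,-\al,\be$ is positive on $\si\smin\{0\}$.
\end{Lemma}
\begin{proof}
Take a finite union $Q$ of closed rational polyhedral cones such that $h_0>1$ on $Q\smin\{0\}$, and the interior of $Q$ contains $\{h_0\ge\sqrt\mu\}$. By \eqref{Eq.growth}, $AQ\smin\{0\}$ lies in the interior of $Q$. Put $Q'=Q\smin{\rm int}(AQ)$. The sets $A^jQ'$, $j\in\Z$, cover exactly $\cD\cup\{0\}$. Two consecutive sets meet along a translate of $\partial Q$, and other pairs meet only at $0$.

Take a finite rational fan with support $Q'$ in which $\partial Q$ and $A\partial Q$ are subfans. We can assume that it contains the translates of the rays of $\pm v$ that lie in $Q'$, and that it is fine enough for the positivity condition. Subdivide the two subfans so that they correspond under $A$. This is possible, as they meet only at $0$. Extend the subdivision to the other cones, in the order of increasing dimension, by starring each of them from an interior rational ray. The translates of the resulting fan form $\Si$.
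\end{proof}

By \eqref{Eq.growth} the fan is locally finite in $\cD$, and $A$ generates a free action on its rays. Let $T_\Si=\bigcup T_\si$ be the associated normal toric space, \cite{Oda}. The map $f$ extends to it. The boundary $D=T_\Si\smin T$ is a locally finite union of compact divisors $D_\nu$, one for each ray $\nu$. We use the following consequence of the local boundedness of regular characters:
\begin{equation}\label{Eq.boundary}
\begin{array}{c}\text{if $z\in T$ tends to a point of $T_\si\smin T$, then $\ord(z)$ tends to infinity}\\ \text{and stays at a bounded distance from $\si$.}\end{array}
\end{equation}
For $\ell\in\{\al,-\al,\be\}$ let $\Om_\ell$ be the union of $\{z\in T|\ \ell(\ord z)>0\}$ and of the sets $T_\si\smin T$, for all $\si$ such that $\ell>0$ on $\si\smin\{0\}$. The sets $\Om_\ell$ are $f$-invariant, they are open by \eqref{Eq.boundary}, and $\Om_\al\cap\Om_{-\al}=\varnothing$. Their union is $\Om:=D\cup\{z\in T|\ h_+(\ord z)>0\}$.

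\begin{Lemma}
The group generated by $f$ acts on $\Om$ freely and properly, and the quotient $X=\Om/\langle f\rangle$ is compact.
\end{Lemma}
\begin{proof}
On each cone of $\Si$ both $h_+$ and $h_-$ are comparable to the norm. Thus by \eqref{Eq.boundary} the function $\log h_1\circ\ord$ is bounded near each point of $\Om$, on the dense subset $\Om\cap T$. Now \eqref{Eq.growth} shows that the action is proper. It is free because $\Z$ has no torsion.

By \eqref{Eq.growth} each orbit in $\Om\cap T$ meets the set $\ord^{-1}\{1\le h_1\le\Lambda\}$. Off a bounded set, $\{1\le h_1\le\Lambda\}$ lies in $\{1\le h_0\le2\Lambda\}$, hence in finitely many cones $\si$. The closure of $\ord^{-1}(\si)$ in $T_\si$ is compact. Therefore $\ord^{-1}\{1\le h_1\le\Lambda\}$ has compact closure, and this closure lies in $\Om$. Its image in $X$ is closed and dense.
\end{proof}

\subsection{The generating series of the machine}
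Define a directed graph. Its vertices are the states of the machine and one more vertex $\iota$. Each edge has a label $(a;b,b')$, with entries in $\{0,\dots,p\}$. Here $0$ is a blank. The edges are:
\begin{itemize}
\item two \emph{marked} edges, namely $\iota\to q_{in}$ with label $(0;1,1)$, and a loop at $q_{in}$ with label $(1;1,1)$;
\item for each instruction $(q,a)\mapsto(q',\mathbf b)$, one edge $q\to q'$ with label $(a;b,b')$, where $bb'$ is the word $\mathbf b$ padded on the right by blanks;
\item a loop with label $(0;0,0)$ at each state other than $q_{in},q_{out}$.
\end{itemize}
Give an edge the weight $\xi^{-a}\eta^b(\eta')^{b'}$, multiplied by $(u-1-\theta)$ if it is marked. Let $P$ be the matrix whose $(q,q')$-entry is the sum of the weights of the edges $q\to q'$. Put
\[
R=\kappa\cdot\begin{pmatrix}P&\xi^{-p-1}I\\ I&0\end{pmatrix}\in GL_r(\C[T]).
\]
The added blocks make $R$ invertible. They correspond to new vertices, which are entered by edges with label $(p+1;0,0)$ and left by edges with label $(0;0,0)$. Let $\mathbf e\in\C^r$ be the basis vector of $q_{out}$, and define
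\begin{equation}\label{Eq.Phi}
\Phi(z)=\sum_{n\ge0}R(fz)R(f^2z)\cdots R(f^nz)\,\mathbf e.\qquad\text{Thus}\quad\Phi(z)=\mathbf e+R(fz)\Phi(fz).
\end{equation}

\begin{Lemma}\label{Thm.Series}
\begin{enumerate}[\rm 1.]
\item The series $\Phi$ converges locally uniformly on $\Om_\be\cap T$ and is meromorphic on $\Om_\be$. Each $A$-orbit of rays on which $\be>0$ contains a ray $\nu$ such that $\Phi$ has no pole along $D_\nu$.
\item Let $g(s)$ be the constant term of the Laurent series in $t$ of the component $\Phi_\iota(z_s(t))$. Then
\begin{equation}\label{Eq.g}
g(s)=\sum_{e\in H}c_e\prod_{j=1}^e(s-2^{-j}),\qquad\text{with }\ c_e\in\Q,\quad 0<c_e\le\tfrac12.
\end{equation}
\end{enumerate}
\end{Lemma}
\begin{proof}
{\bf 1.} Each character $\chi$ occurring in $R$ is trivial on the first block and equals $\kappa$ on the second. Hence
\[
\langle\chi,A^jx\rangle=c\cdot\mu^{3j}\be(x)+O(\mu^{5j/2}|x|).
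\]
Here $c>0$, because $\langle\kappa,A^jw\rangle=n_{3j}\to+\infty$. By \eqref{Eq.boundary}, near any point of $\Om_\be$ the vector $x=\ord z$ satisfies $\be(x)\ge c'(1+|x|)$, with $c'>0$. So there is $j_0$ such that $\|R\circ f^j\|\le\frac12$ in this neighbourhood, for all $j\ge j_0$. These matrices extend holomorphically over $D$, by normality. Thus $\Phi$ is locally a finite sum of holomorphic vectors multiplied by characters.

If $\be(\nu)>0$, replace $\nu$ by $A^i\nu$ with $i\gg1$. Then $\langle\chi,A^j\nu\rangle\ge0$ for all $j\ge1$ and all $\chi$ in $R$. So no factor in \eqref{Eq.Phi} has a pole along $D_\nu$.

{\bf 2.} The points $z_s(t)$, $t\in\C^*$, lie in $\Om_\be$. The component $\Phi_\iota$ is a sum over the paths from $\iota$ to $q_{out}$. By \eqref{Eq.values}, a path with labels $(a_j;b_j,b'_j)$, $j=1,\dots,n$, contributes
\[
t^{\sum_j(b_jn_{2j}+b'_jn_{2j+1}-a_jn_j)}\cdot2^{-\sum_jn_{3j}}\cdot\prod_{j\text{-th edge marked}}(s-2^{-j}).
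\]
Put $a_i=0$ for $i>n$. By \eqref{Eq.digits} the exponent of $t$ vanishes if and only if
\begin{equation}\label{Eq.queue}
a_1=0,\qquad a_{2j}=b_j,\qquad a_{2j+1}=b'_j\qquad\text{for }j=1,\dots,n.
\end{equation}
In particular $a_j\le p$ for all $j$, so the path avoids the new vertices.

Regard the word $a_{j+1}\cdots a_{2j+1}$ as the queue after $j$ steps. Condition \eqref{Eq.queue} says that each edge deletes the first symbol of the queue and appends $b_jb'_j$, and that only blanks remain at the end. The path starts with $e\ge1$ marked edges, which produce the queue $1^{e+1}$. Then it leaves $q_{in}$, and from there on it is forced. Up to skipping blanks, it follows the run of the machine on $1^{e+1}$. So for a given $e$ there is exactly one such path if $e\in H$, and none otherwise.
\end{proof}

For $|s|\le\frac14$ formula \eqref{Eq.g} gives $|g(s)|\le\frac34$. Put $c_e=0$ for $e\notin H$. Then $g(2^{-e-1})$ is a linear combination of $c_1,\dots,c_e$ with explicit rational coefficients, and the coefficient of $c_e$ is non-zero. Thus the values $g(2^{-e})$ are rational. An algorithm that computes them, even for all but finitely many $e$, would compute the $c_e$ and decide $H$. This proves part 2 of Theorem \ref{Thm.Curves}.

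\subsection{Proof of part 1 of Theorem \ref{Thm.Curves}}\mbox{}

\noindent{\bf Step 1.} (A twisted bundle.) Cover $\Om$ by $\Om'=\Om_\be\cup\Om_{-\al}$ and $\Om''=\Om_\al$. The intersection lies in $\Om_\be$. Over $\Om'\cap T$ and $\Om''\cap T$ take the trivial bundles with fibre $\C^r\oplus\C$ and coordinates $(\zeta',\zeta_0)$, resp. $(\zeta'',\zeta_0)$. Glue them by
\[
\zeta''=\zeta'+\zeta_0\Phi(z).
\]
Lift $f$ by $\zeta_0\mapsto\zeta_0$, \ $\zeta'\mapsto R(fz)^{-1}\zeta'$ and $\zeta''\mapsto R(fz)^{-1}(\zeta''-\zeta_0\mathbf e)$. The two lifts agree, by \eqref{Eq.Phi}. As $\Phi$ is meromorphic, one can speak about sections that are meromorphic along $D$.

We define when such a section is \emph{regular along $D_\nu$}. Choose one ray in each $A$-orbit, as in Lemma \ref{Thm.Series}.1 when $\be>0$ on the orbit. The rays of $v$ and $-v$ lie in distinct orbits, and we choose them. For a chosen ray $\nu$, regularity means that the coordinates $(\zeta',\zeta_0)$, resp. $(\zeta'',\zeta_0)$, have no pole along $D_\nu$. The only exception is $D_{-v}\subset\Om_{-\al}$, where we use the coordinates $(\xi\zeta',\zeta_0)$. The two charts give the same condition, because either $\Phi$ has no pole along $D_\nu$ or $D_\nu\cap\Om_\be=\varnothing$. Transport the conditions to all other rays by the lift of $f$.

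Let $\cE$ be the sheaf of sections that are regular along all the $D_\nu$. Locally it is defined by finitely many conditions of the form ``$G_\nu\zeta$ has no pole along $D_\nu$'', with $G_\nu\in GL_{r+1}(\C[T])$. So it is locally the kernel of a map of coherent sheaves,
\[
\cO(iD)^{r+1}\to\bigoplus_\nu\big(\cO(jD)/\cO(jD-jD_\nu)\big)^{r+1},\qquad j\gg i\gg1.
\]
Hence $\cE$ is coherent. It is locally free along the torus orbits of codimension at most one, and it descends to $X$. Take its bundle of lines over this locus, and let $W_0$ be the closure of this bundle in ${\rm Proj}\,{\rm Sym}(\cE^\vee)$. This is a compact irreducible complex space over $X$.

\medskip\noindent{\bf Step 2.} (The curves.) Let $O_{\pm v}\subset D_{\pm v}$ be the open orbits. The union $T\cup O_v\cup O_{-v}$ is isomorphic to $\P^1\times O_v$, and $z_s$ extends to one of its $\P^1$-fibres, with $z_s(0)\in O_v$. This curve lies in $\Om$. It embeds into $X$, because $\theta=2^{-j}$ on its image under $f^j$, and because the orbits of the rays are free and distinct. The disc $|t|<1$ lies in $\Om''$, and the set $t\neq0$ lies in $\Om'$.

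Split the Laurent series, $\Phi(z_s(t))=\Phi_{\ge0}+\Phi_{<0}$. The formulas
\[
\zeta_0=1,\qquad\zeta''=\Phi_{\ge0},\qquad\zeta'=-\Phi_{<0}
\]
define a lifting $C^0_s\subset W_0$ of this curve, holomorphic in $s$. (At $t=\infty$ the coordinate $\xi\zeta'=t\zeta'$ is regular.) The lifting lies in the smooth locus of $W_0$, and $\zeta''_\iota=g(s)$ at $t=0$. The subbundle $\{\zeta_0=0\}$ restricts to $\cO(-1)^r$ on the curve. Thus we get the exact sequence
\begin{equation}\label{Eq.normal}
0\to\cO(-1)^r\to\cN_{C^0_s}\to\cO\otimes T_{z_s(0)}O_v\to0.
\end{equation}

\noindent{\bf Step 3.} (Recording $s$ and $g(s)$.) In $W_0\times\P^1\times\P^1$ consider the points
\[
\big((z_s(0),[\zeta'':1]),\ s,\ \zeta''_\iota\big),\qquad s\in\C\smin\{-1\},\quad\zeta''\in\C^r.
\]
Let $\Xi$ be the closure of this set. The divisor $D_v$ is a complete variety inside $\Om''$, and near it $\cE$ is algebraic in the coordinates $(\zeta'',\zeta_0)$. Hence $\Xi$ is a compact analytic subset, smooth at the listed points. The curve $C^0_s\times\{(s,g(s))\}$ meets $\Xi$ only at $t=0$, and the ideal of $\Xi$ restricts to $(t)$ on this family of curves.

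Blow up $\Xi$, and resolve the singularities without changing the smooth locus, \cite{BM}. We get a compact manifold $W$, its projection $\rho$ to $\P^1\times\P^1$, and the family of strict transforms $C_s$.

The space $H^0(\cN_{C_0})$ consists of those sections of $\cN_{C^0_0}\oplus\cO^2$ whose value at $t=0$ is tangent to $\Xi$. The image of such a section in $T_{z_0(0)}O_v$ is a multiple of $\partial_sz_s(0)$. If this multiple is zero, then the component in $\cN_{C^0_0}$ vanishes, by \eqref{Eq.normal}. Then the component in $\cO^2$ vanishes too, as $\Xi$ is locally a graph over its image in $W_0$. Thus $h^0(\cN_{C_0})\le1$. The family $C_s$ gives a non-zero section.\qed

\section{From the values of $g$ to Chern classes}\label{Sec.Chern}

\subsection{A family of K3 surfaces}\label{Sec.K3}
Divide the total space of $\cO(1)^{\oplus2}\to\P^1$ by the lattice of sections $(a+is\bar b,\ b-is\bar a)$, with $a,b\in\Z[i]$. This is the twistor family of complex structures on the real torus $\C^2/\Z[i]^2$. Blow up the sixteen $2$-torsion sections and divide by $\pm1$. We get a smooth family $\cK\to\P^1$ of Kummer K3 surfaces $K_s$, with holomorphic forms
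\[
\omega_s=(da+is\,d\bar b)\wedge(db-is\,d\bar a).
\]
Take the real $2$-tori $\{a,b\in\R\}$ and $\{b=0\}$, translated off the $2$-torsion points and suitably oriented. Their images in $K_s$ are Poincar\'e dual to integral classes $\ga',\ga''$, and
\[
\textstyle\int\ga'\wedge\omega_s=1-s^2,\qquad\int\ga''\wedge\omega_s=2s.
\]
The function $2s/(1-s^2)$ is injective on the unit disc. Therefore a small deformation $(K,\omega)$ of $K_s$, $|s|<1$, has a well defined \emph{period} $\pi(K)$ in this disc, given by
\[
\frac{2\pi(K)}{1-\pi(K)^2}=\frac{\int\ga''\wedge\omega}{\int\ga'\wedge\omega}.
\]
It depends holomorphically on $K$, and $\pi(K_s)=s$. For a reduced fraction $x=\frac mn\in(-1,1)$ put $\ga(x)=(n^2-m^2)\ga''-2mn\ga'$. This class is non-zero. It is of type $(1,1)$ on $K$ if and only if $\pi(K)=x$.

\begin{Lemma}\label{Thm.Hodge}
Take two such deformations $K,\tilde K$, and the classes $\ga=\ga(x)$ on $K$ and $\tilde\ga=\ga(y)$ on $\tilde K$. If $(\ga+\tilde\ga)^2$ is of type $(2,2)$ on $\P^1\times K\times\tilde K$, then $\pi(K)=x$ and $\pi(\tilde K)=y$.
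\end{Lemma}
\begin{proof}
The classes $\ga^2,\tilde\ga^2$ are of type $(2,2)$, hence so is $\ga\otimes\tilde\ga$. Its $(4,0)$-part vanishes. So one of the two real classes, say $\ga$, is of type $(1,1)$. Then the $(3,1)$-part is $\ga\otimes\tilde\ga^{2,0}$. Thus $\tilde\ga$ is of type $(1,1)$ as well.
\end{proof}

\subsection{A manifold whose deformations remember $g$}

\begin{Proposition}\label{Thm.Z}
In every sufficiently large dimension there exist a compact complex manifold $Z=Z_0$, a deformation $\{Z_s\}$ over $(\C,o)$, and classes $c(x,y)\in H^2(Z,\Z)$, for $x,y\in\Q\cap(-1,1)$, with the following properties.
\begin{enumerate}[\rm 1.]
\item The classes $c(x,y)$ are integral combinations of finitely many fixed classes, with coefficients computable from $(x,y)$.
\item For $s=2^{-e}$, $e\gg1$, the class $c(s,g(s))$ is the Chern class of a holomorphic line bundle on $Z_s$.
\item There exist $l\ge1$ and $\de>0$ satisfying: if a smooth integrable structure $J'$ is $\de$-close to $J_Z$ in $C^l$, and $(Z,J')$ carries a holomorphic vector bundle with $c_2=-c(x,y)^2$, then $|x|<\frac14$ and $y=g(x)$.
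\end{enumerate}
\end{Proposition}
\begin{proof}
A deformation of $W$ can change the function $g$. We first show that fixing finitely many values prevents this, and then build these values into $Z$.

\medskip\noindent{\bf Step 1.} Take the compact manifold $M=W\times_{\P^1\times\P^1}(\cK\times\cK)$ and its pairwise disjoint submanifolds $S_s=C_s\times K_s\times K_{g(s)}$. The bundle $\cN_{S_0}$ is the pullback of $\cN_{C_0}$, hence $h^0(\cN_{S_0})=1$.

Consider the reduced relative Douady space of the Kuranishi family of $M$. Let $\cH$ be a small neighbourhood of $[S_0]$ in it, with the projection $\tau:\cH\to\Def(M)$. By \S\ref{Sec.Deformations}.iv the members of $\cH$ are products $\P^1\times K\times\tilde K$. Their periods are holomorphic functions $\pi_1,\pi_2$ on $\cH$, with values $(s,g(s))$ at $[S_s]$.

The kernel of $d\tau$ at $[S_0]$ lies in $H^0(\cN_{S_0})$. So it is spanned by $\partial_s$, and $d\pi_1(\partial_s)=1$. Thus $(\tau,\pi_1)$ embeds the germ of $\cH$ into $\Def(M)\times\C$. After shrinking, there are a disc $\Delta\subset\{|s|<\frac14\}$ around $0$ and a holomorphic function $G$ on $\Def(M)\times\Delta$ such that
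\begin{equation}\label{Eq.G}
\pi_1(\cH)\subseteq\Delta,\qquad\pi_2=G(\tau,\pi_1)\ \text{ on }\cH,\qquad G(o,s)=g(s).
\end{equation}

Consider the functions $G(\cdot,2^{-e})-g(2^{-e})$ on $\Def(M)$, for all $e\gg1$. By Noetherianity, the ideal they generate at $o$ is generated by finitely many of them, corresponding to some points $s_1,\dots,s_m$. Here $[S_{s_j}]\in\cH$. All these functions then vanish on each irreducible component, passing through $o$, of the zero set of the $m$ generators. Applying the identity theorem in $\Delta$ we get, for $\tau$ near $o$:
\begin{equation}\label{Eq.Noether}
\text{if }\ G(\tau,s_j)=g(s_j)\ \text{ for }j=1,\dots,m,\quad\text{then }\ G(\tau,\cdot)=g\ \text{ on }\Delta.
\end{equation}

\noindent{\bf Step 2.} Fix any $d\ge0$, this adjusts the dimension. For $|s|<\min s_j$ put
\[
V_s=M\times S_s\times S_{s_1}\times\cdots\times S_{s_m}\times(\P^1)^d.
\]
Number the factors $S_\bullet$ by $j=0,\dots,m$. Let $\Ga_j\subset V_s$ be the locus where the point of $M$ coincides with the point of the $j$-th factor. These submanifolds are disjoint, and each is a product of K3 surfaces and lines. Define $Z_s$ as the blowup of $V_s$ along all of them.

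Put $(x_0,y_0)=(x,y)$, and $(x_j,y_j)=(s_j,g(s_j))$ for $j\ge1$. On the $j$-th factor take the class $\ga(x_j)+\ga(y_j)$, with summands coming from its first and second K3 surface. Let $c(x,y)$ be the sum of the pullbacks of these classes. Part 1 is clear. Part 2 follows from the Lefschetz theorem on $(1,1)$-classes, applied to each K3 factor.

\medskip\noindent{\bf Step 3.} Take any deformation $\{Z_b\}$ of $Z$ over a smooth germ. We claim that the conclusion of part 3 holds for $Z_b$, for all $b$ in a neighbourhood of $o$ that does not depend on $(x,y)$.

By \S\ref{Sec.Deformations}.ii, $Z_b$ is the blowup of a deformation $V_b$ of $V_0$ along deformations $\Ga_{j,b}$ of $\Ga_j$. Moreover, the projection $V_0\to M$ deforms to maps $V_b\to M_b$. The family $\{M_b\}$ is induced by a map $b\mapsto\tau(b)\in\Def(M)$.

By \S\ref{Sec.Deformations}.iv the manifolds $\Ga_{j,b}$ are products. Choosing points in the other factors, we get a family of slices $S_{j,b}\subset\Ga_{j,b}$ that deforms the $j$-th factor. For small $b$ the map $S_{j,b}\to M_b$ is an embedding. It defines a point of $\cH$ over $\tau(b)$.

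Suppose $-c(x,y)^2$ is the second Chern class of a holomorphic bundle on $Z_b$. The exceptional divisor over $\Ga_{j,b}$ is K\"ahler, so $c(x,y)^2$ is of type $(2,2)$ on it. Pullback to a projective bundle is injective and preserves types. Hence this class is of type $(2,2)$ on $\Ga_{j,b}$, and then on $S_{j,b}$. There it equals $(\ga(x_j)+\ga(y_j))^2$. By Lemma \ref{Thm.Hodge} the periods of $S_{j,b}$ are $(x_j,y_j)$. Thus \eqref{Eq.G} gives $x_j\in\Delta$ and $y_j=G(\tau(b),x_j)$, for $j=0,\dots,m$. The equations with $j\ge1$ imply $G(\tau(b),\cdot)=g$, by \eqref{Eq.Noether}. Then the equation with $j=0$ reads $y=g(x)$.

\medskip\noindent{\bf Step 4.} Resolve the singularities of the reduced space $\Def(Z)$. Apply Step 3 at each point of the compact fibre over $o$. As the resolution is proper, the conclusion holds over a neighbourhood of $o\in\Def(Z)$. Now part 3 follows from \S\ref{Sec.Deformations}.i.
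\end{proof}

\section{Uniform stability of $\P^1$-bundles}\label{Sec.Stability}

We need one constant $\ep$ that serves infinitely many topological types of bundles. No bound on the transition functions is assumed below.

\begin{Lemma}\label{Thm.Uniform.Stability}
Fix a compact complex manifold $Z$, a finite open cover $\{U_a\}$, and numbers $l\ge1$, $\de>0$. There exists $\ep>0$ with the following property. Let $L$ be a smooth complex line bundle on $Z$, trivialized over each $U_a$. Let $J$ be a smooth integrable structure on $Y=\P(\C\oplus L)$ that is $\ep$-close to $J_Z\oplus J_{\P^1}$ in $C^{l+2}(U_a\times\P^1)$, for each $a$. Then there exist a smooth integrable structure $J'$ on $Z$, $\de$-close to $J_Z$ in $C^l$, and a holomorphic vector bundle on $(Z,J')$ with $c_2=-c_1(L)^2$.
\end{Lemma}
\begin{proof}
{\bf Step 1.} Take a coordinate ball $V\subset\C^n$ whose closure lies in some $U_a$. For $x\in\overline V$ we look for a $J$-holomorphic curve that is the graph of a map $x+\phi:\P^1\to\C^n$, with $\phi(0)=0$. Along the graph split $TY$ into the tangent space of the graph and $\C^n$. Write
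\[
J=\begin{pmatrix}J_1&*\\ \Theta&J_2\end{pmatrix}.
\]
Thus $\Theta$ is a $\C^n$-valued $1$-form on $\P^1$, and the graph is $J$-holomorphic if and only if $\Theta=0$. The identity $J^2=-1$ gives $\Theta J_1+J_2\Theta=0$. For small $\ep$ and $\phi$, the blocks $J_1,J_2$ are close to the standard structures. Hence $|\Theta^{1,0}|\le\frac12|\Theta|$, and it suffices to solve $\Theta^{0,1}=0$.

For the product structure one has $\Theta=2i\bar\partial\phi$. The operator $\bar\partial$ is an isomorphism from $\{\phi\in C^{1,1/2}|\ \phi(0)=0\}$ onto the $(0,1)$-forms of class $C^{0,1/2}$, because $H^1(\P^1,\cO)=0$. The map $(J,x,\phi)\mapsto\Theta^{0,1}$ is of class $C^l$, when $J$ runs over all endomorphisms of class $C^{l+2}$. The implicit function theorem gives solutions $\phi_x$, and the map $x\mapsto\phi_x$ tends to zero in $C^l(\overline V,C^{1,1/2})$ as $\ep\to0$.

Denote the graphs by $F_x$. The map $(x,y)\mapsto(x+\phi_x(y),y)$ is $C^1$-close to the inclusion. So the curves $F_x$, $x\in V$, are disjoint and fill an open set $Y_V$. This set contains $V'\times\P^1$, for any prescribed $V'\Subset V$, once $\ep$ is small.

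\medskip\noindent{\bf Step 2.} The normal bundle of $F_x$ has degree zero. It is generated by the holomorphic sections obtained by varying $x$. Hence it is trivial. By \S\ref{Sec.Deformations}.iii a neighbourhood of $F_x$ is isomorphic to (ball)$\times\P^1$. The nearby curves $F_{x'}$ are compact, so they are fibres of this product.

Therefore $Y_V\to V$, $F_x\mapsto x$, is a holomorphic $\P^1$-bundle for a smooth integrable structure $J'$ on $V$. Explicitly, $J'$ is the quotient structure on $T_xV\cong T_{(x,0)}Y/T_{(x,0)}F_x$. It is determined by $J$ and $d\phi_x(0)$, so it tends to $J_Z$ in $C^l$ as $\ep\to0$. In particular $|x|^2$ is strictly plurisubharmonic for $J'$. Thus every compact connected $J$-holomorphic curve in $Y_V$ is one of the $F_x$.

\medskip\noindent{\bf Step 3.} Fix finitely many such balls $V$, with smaller balls $V'\Subset V$ that still cover $Z$. The curve $F_x$ passes through the point $0\in L_x$, and its projection to $Z$ has small diameter. These two properties do not refer to a trivialization. If $x\in V'_1\cap V'_2$, then the curve constructed over $V_1$ lies in $Y_{V_2}$. By Step 2 it coincides with the curve constructed over $V_2$. So the local fibrations and the structures $J'$ glue. We get a holomorphic $\P^1$-bundle $\varpi:(Y,J)\to(Z,J')$. None of the conditions imposed on $\ep$ involves $L$.

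The zero section of $L$ is a smooth section of $\varpi$. Let $L'$ be the restriction of the relative tangent bundle $T_\varpi$ to it. As real bundles, both $L'$ and $L$ are isomorphic to the normal bundle of this section. Hence $c_1(L')=\pm c_1(L)$. Filter the holomorphic bundle $\varpi_*T_\varpi$, of rank three, by the order of vanishing along the section. The graded pieces of this smooth filtration are $L'$, $\C$, $(L')^{-1}$. Thus $c_2(\varpi_*T_\varpi)=-c_1(L)^2$.
\end{proof}

\section{Compact complex manifolds without Nash atlases}\label{Sec.Main}

Take the family $\{Z_s\}$ of Proposition \ref{Thm.Z}. For $s=2^{-e}$, $e\gg1$, choose a holomorphic line bundle $L_e$ on $Z_s$ with Chern class $c(s,g(s))$. Put $Y_e=\P(\cO\oplus L_e)$.

\begin{Theorem}\label{Thm.Main}
There exist an integer $k$ and infinitely many $e$ such that neither $Y_e$ nor any sufficiently small deformation of $Y_e$ has a semialgebraic $C^k$-model. In particular, none of these manifolds has a Nash atlas. Such manifolds exist in every sufficiently large dimension.
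\end{Theorem}
\begin{proof}
{\bf Step 1.} (The fixed data.) Take $l,\de$ from Proposition \ref{Thm.Z}. Realize the smooth manifold $Z$ as a Nash submanifold of $\R^N$ defined over the real algebraic numbers, \S\ref{Sec.Conventions}.iv. View $\{Z_s\}$ as a smooth family of structures $J_s$ on it, and view $\P^1$ as the unit sphere in $\R^3$. We treat tensors as matrix-valued functions. The $C^j$-norms are computed with the tangential projections of the coordinate vector fields.

Each of the fixed classes in Proposition \ref{Thm.Z}.1 is the Chern class of the pullback of the tautological bundle under a map from $Z$ to a complex projective space. We can choose this map Nash and defined over the real algebraic numbers. (Approximate by polynomials with rational coefficients, and retract.)

Cover $Z$ by its intersections $U_a$ with finitely many small rational balls. We can assume that all these line bundles have fixed Nash trivializations near each $\overline U_a$, defined over the real algebraic numbers. We can also assume that $\overline U_a$ lies in a coordinate polydisc of $Z_s$, for all small $s$. Taking tensor products we get bundles $L(x,y)$ with Chern classes $c(x,y)$. Their transition functions are computable from $(x,y)$. Put $Y(x,y)=\P(\C\oplus L(x,y))$.

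Take a rational $\ep$ as in Lemma \ref{Thm.Uniform.Stability}, for $Z,\{U_a\},l,\de$. Finally, take a matrix $J_*$ of polynomials with rational coefficients such that $\|J_*-J_Z\|_{C^{l+2}}<\ep/4$.

\medskip\noindent{\bf Step 2.} (Certificates.) A \emph{certificate} for $(x,y)$ consists of a semialgebraic almost complex structure $J$ on $Y(x,y)$, of class $C^{l+3}$ and with zero Nijenhuis tensor, and of complex-valued polynomials $\psi_a$ without zeros on $\overline U_a$. We require that in the fixed trivializations, rescaled by $\psi_a$, one has
\begin{equation}\label{Eq.certificate}
\|J-J_*\oplus J_{\P^1}\|_{C^{l+2}(\overline U_a\times\P^1)}<\ep/2\qquad\text{for all }a.
\end{equation}

Bound the number and the degrees of the polynomials that describe $J$ and the $\psi_a$. Under such a bound, the existence of a certificate is a first-order sentence with real algebraic parameters, in which the coefficients are quantified. This sentence is computable from $(x,y)$ and the bound. Apply Tarski's algorithm to all these sentences. We conclude that the set $\mathcal R\subset\Q^2$ of pairs that have a certificate is recursively enumerable.

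\medskip\noindent{\bf Step 3.} We claim: \emph{if $(x,y)\in\mathcal R$, then $y=g(x)$.}

By \S\ref{Sec.Deformations}.v the structure $J$ defines a complex manifold, with charts of class $C^{l+3}$. Approximate the identity map from $Y(x,y)$ to this manifold, in $C^{l+3}$, by a $C^\infty$-diffeomorphism. The pullback of $J$ is smooth and integrable, and it still satisfies \eqref{Eq.certificate}. Thus it is $\ep$-close to $J_Z\oplus J_{\P^1}$. Lemma \ref{Thm.Uniform.Stability} gives a structure $J'$, $\de$-close to $J_Z$, and a holomorphic bundle on $(Z,J')$ with $c_2=-c(x,y)^2$. Now apply Proposition \ref{Thm.Z}.3.

\medskip\noindent{\bf Step 4.} Put $k=l+4$. Let $s=2^{-e}$ be so small that $Y_e$ is defined and $\|J_s-J_Z\|_{C^{l+2}}<\ep/4$. We claim: \emph{if $Y_e$, or a sufficiently small deformation of $Y_e$, has a semialgebraic $C^k$-model, then $(s,g(s))\in\mathcal R$.}

The bundles $L_e$ and $L(s,g(s))$ are smoothly isomorphic. Thus $Y_e$ is a complex structure on $Y(s,g(s))$. Near $\overline U_a$ the bundle $L_e$ has a holomorphic trivialization. It differs from the fixed one by a smooth function without zeros, and in it the structure equals $J_s\oplus J_{\P^1}$. Approximate these functions by polynomials $\psi_a$. Then the structure of $Y_e$ satisfies \eqref{Eq.certificate}. The inequality is strict, so it also holds for the small deformations of $Y_e$.

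A model of one of these manifolds is a $C^{k+1}$-diffeomorphism from $Y(s,g(s))$ onto a semialgebraic submanifold $Y'$ of a Euclidean space, with semialgebraic complex structure. Approximate it by a semialgebraic map, using polynomials in the charts and a semialgebraic partition of unity of class $C^{k+1}$. Compose with the nearest point retraction onto $Y'$. We get a semialgebraic $C^k$-diffeomorphism, arbitrarily $C^k$-close to the initial one. The pullback of the structure of $Y'$ is semialgebraic, integrable, of class $C^{l+3}$, and it satisfies \eqref{Eq.certificate}. This is a certificate.

\medskip\noindent{\bf Step 5.} Suppose $(2^{-e},g(2^{-e}))\in\mathcal R$ for all $e\gg1$. Given such an $e$, list $\mathcal R$ until a pair $(2^{-e},y)$ appears. By Step 3 we have $y=g(2^{-e})$. So the sequence $g(2^{-e})$ is computable, contradicting Theorem \ref{Thm.Curves}.

Hence $(2^{-e},g(2^{-e}))\notin\mathcal R$ for infinitely many $e$. By Step 4, the corresponding manifolds $Y_e$ and their small deformations have no semialgebraic $C^k$-model. By Lemma \ref{Thm.Atlas.gives.Model} they have no Nash atlas. Finally, $\dim Y_e=\dim Z+1$ can be any sufficiently large integer.
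\end{proof}

\begin{Remark}
\begin{enumerate}[\bf i.]
\item The proof works for any expansion of the real field with a decidable first-order theory. In Step 2 one runs over all the formulas, with quantified parameters. So no such structure contains definable $C^k$-models, for all $k$, of all compact complex manifolds.
\item The proof does not tell which $e$ work. Nor does it bound the dimension, as the number $m$ in \S\ref{Sec.Chern} comes from Noetherianity. We do not know whether every compact K\"ahler manifold, or even every K3 surface, has a Nash atlas.
\end{enumerate}
\end{Remark}

\end{document}
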